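\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\newcommand{\Z}{\mathbb Z}
\newcommand{\FF}{\mathbb F}
\newcommand{\PD}{\mathsf{PD}}
\newcommand{\bH}{\mathbf H}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{im}

\title{Poincar\'e duality, degree one maps, and finite quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an orientable Poincar\'e duality group of dimension $3$ and let $n\geq 1$. Then there is a closed hyperbolic $3$-manifold $M$ and a degree one map $M\to BG$ such that every homomorphism from $\pi_1M$ to a group of order at most $n$ factors through $G$. Hence no finite list of finite quotients and non-quotients separates $G$ from the closed $3$-manifold groups. Moreover, the fundamental group of an orientable $3$-dimensional Poincar\'e complex is a limit of $3$-manifold groups in this sense if and only if each of its finite subgroups is.
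\end{abstract}
\maketitle

\section{Introduction}

Wall asked whether every Poincar\'e duality group is the fundamental group of a closed aspherical manifold \cite[Problem G2]{Wal79}. In dimension $2$ the answer is yes, by Eckmann--M\"uller \cite{EM80} and Eckmann--Linnell \cite{EL83}. In dimensions at least $4$ Davis found counterexamples that are not finitely presented \cite{Dav98}, and a finitely presented counterexample in dimension $4$ has recently been announced \cite{Ope26}. In dimension $3$ the question is open. Bowditch settled the Seifert case \cite{Bow04}, and Kapovich--Kleiner proved an algebraic core theorem \cite{KK05}; see \cite{HT26} for recent progress. Profinite and pro-$p$ completions of $\PD_3$-groups have been studied by Kochloukova--Zalesskii \cite{KZ08} and Boileau--Boyer \cite{BB19}. Hillman's article \cite{Hil16} surveys the subject.

Poincar\'e duality alone does not force a $3$-complex to be a manifold. Swan constructed a $3$-dimensional Poincar\'e complex with fundamental group $S_3$ \cite{Swa60b}, whereas Milnor had shown that a finite group acting freely on a mod $2$ homology sphere has only central involutions \cite{Mil57}. Lee interpreted Milnor's obstruction as a \emph{semicharacteristic}, that is, a parity constraint on the homology of a finite cover \cite{Lee73} (see also \cite{DM89}). Building on work of Dunfield--Thurston \cite{DT06}, Sawin and Wood determined all the constraints on which finite groups can and cannot simultaneously be quotients of a closed oriented $3$-manifold group \cite{SW24}. There are four. Two follow from Poincar\'e duality. The other two are parity constraints generalising Lee's, and their proofs use Heegaard splittings and cobordism.

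This leaves the following form of Wall's question: \emph{can finitely many finite groups witness that a $\PD_3$-group is not a $3$-manifold group?} They do so for Swan's example. We show that for an orientable $\PD_3$-group they never do.

For a finitely generated group $\Gamma$, let $\Gamma[n]$ be the quotient of $\Gamma$ by the intersection of its normal subgroups of index at most $n$. This is a finite group. We call $\Gamma$ \emph{approximable} if for every $n$ there is a closed oriented $3$-manifold $M$ with $(\pi_1M)[n]\cong\Gamma[n]$. Equivalently, the profinite completion $\widehat\Gamma$ lies in the closure of the set of completed $3$-manifold groups, in the topology of \cite{SW24}.

\begin{thmx}\label{A}
Let $G$ be an orientable $\PD_3$-group and let $n\geq1$. Then there is a closed oriented hyperbolic $3$-manifold $M$ and a degree one map $f\colon M\to BG$ such that
\[f^*\colon\Hom(G,Q)\to\Hom(\pi_1M,Q)\]
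is a bijection for every group $Q$ of order at most $n$. In particular, $G$ is approximable.
\end{thmx}

We do not assume that $G$ is finitely presented, residually finite, or good in the sense of Serre, nor that it satisfies the Farrell--Jones conjecture. Hillman proposed attacking Wall's question by improving a degree one map $M_0\to BG$ through Dehn surgery on links that are null-homotopic in $BG$ \cite{Hil12}, \cite[\S5]{Hil16}. Our manifold $M$ is obtained in this way from an arbitrary $M_0$.

\begin{remark}
The manifold $M$ depends on $n$, so Theorem~\ref{A} does not answer Wall's question itself. Indeed, Sawin and Wood found finite groups that are approximable but are not $3$-manifold groups.
\end{remark}

One consequence is that Milnor's theorem holds for $\PD_3$-groups.

\begin{corx}\label{B}
Let $G$ be an orientable $\PD_3$-group and let $N$ be a normal subgroup of finite index with $H^1(N;\FF_2)=0$. Then $G/N$ acts freely on a closed $3$-manifold with the mod $2$ homology of $S^3$, and so every involution in $G/N$ is central.
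\end{corx}

Thus Swan's complex is not the plus construction of any aspherical Poincar\'e complex. We can also decide approximability for all orientable $\PD_3$-complexes.

\begin{thmx}\label{C}
Let $X$ be an orientable $\PD_3$-complex. Then $\pi_1X$ is approximable if and only if every finite subgroup of $\pi_1X$ is approximable.
\end{thmx}

The approximable finite groups are classified in \cite[\S8]{SW24}: they are the spherical $3$-manifold groups and certain groups $Q(8a,b,c)\times\Z/d$.

The main ingredient in these results is the following parity theorem. A representation is \emph{symplectic} if it preserves a non-degenerate alternating form.

\begin{thmx}\label{D}
Let $G$ be an orientable $\PD_3$-group, let $M$ be a closed oriented $3$-manifold, and let $f\colon M\to BG$ have degree one. If $V$ is a symplectic representation of $G$ over a finite field, then
\[\dim H^1(M;V)\equiv\dim H^1(G;V)\pmod 2.\]
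\end{thmx}

The delicate case is characteristic $2$. There we write the difference of the two dimensions as the trace on $V$ of a single matrix over $\Z G$, which plays the role of Dickson's invariant. We then show that the trace of this matrix in the group ring is fixed by Frobenius. Using Frobenius to confine the support of a trace is the method of Formanek \cite{For73} and Bass \cite{Bas76} for idempotents. For related invariants of quadratic forms, going back to Clauwens, see \cite{Wol05}.

\subsection*{Structure of the paper}
In Section~\ref{s:prelim} we collect what we need about Poincar\'e duality in dimension $3$ and state the theorem of Sawin and Wood.

In Section~\ref{s:kernel} we attach a pair of Lagrangians to a degree one map and prove Theorem~\ref{D}.

In Section~\ref{s:approx} we prove the remaining results. Section~\ref{ss:groups} shows that $\PD_3$-groups are approximable, Section~\ref{ss:milnor} proves Corollary~\ref{B}, and Section~\ref{ss:complexes} proves Theorem~\ref{C}. Section~\ref{ss:surgery} develops surgeries that small finite groups cannot see, and Section~\ref{ss:A} uses them to prove Theorem~\ref{A}.

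Finally, in Section~\ref{s:example} we show how the parity theorem fails for Swan's complex.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation}
Our conventions are as follows.
\begin{itemize}
\item Closed $3$-manifolds are connected and oriented. Representations are finite dimensional, and $V^\vee$ is the dual of $V$.
\item The group ring $\Z G$ has the involution $g\mapsto g^{-1}$, which we use to convert between left and right modules.
\item If $a$ is an $r\times r$ matrix over $\Z G$, then $a^*$ is its conjugate transpose and $a_V$ is the induced endomorphism of $V^r$.
\item Continuous (co)homology is written $\bH$. For a finite $\Gamma$-module $V$, the map $\bH^i(\widehat\Gamma;V)\to H^i(\Gamma;V)$ is bijective for $i\leq1$ and injective for $i=2$ \cite[I.2.6]{Ser97}.
\end{itemize}

We will twice use a theorem of Swan \cite{Swa60a}: if $Q$ is finite and $p$ is prime, then every finitely generated projective $\Z Q$-module becomes free over $\Z_{(p)}Q$.

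\subsection{Background on Poincar\'e duality}
An \emph{orientable $\PD_3$-group} is a group $G$ of type $\mathsf{FP}$ with a class $[G]\in H_3(G;\Z)$ such that
\[-\cap[G]\colon H^i(G;V)\to H_{3-i}(G;V)\]
is an isomorphism for every $i$ and every module $V$. Such a group is finitely generated and torsion-free. A map $f\colon M\to BG$ from a closed $3$-manifold has \emph{degree one} if $f_*[M]=[G]$.

\begin{lemma}\label{degree}
Degree one maps $f\colon M\to BG$ exist. Each is surjective on fundamental groups and injective on cohomology with coefficients in any $G$-module.
\end{lemma}
\begin{proof}
Existence holds because $\Omega_3^{SO}(Y)\cong H_3(Y;\Z)$ for every CW complex $Y$. Injectivity follows from the identity $f_*(f^*u\cap[M])=u\cap[G]$. Let $S$ be the image of $\pi_1M$. By Shapiro's lemma and duality, $H_3(S;\Z)\to H_3(G;\Z)$ is identified with the augmentation $\Z[G/S]^G\to\Z$. This is onto only if $S=G$.
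\end{proof}

The next fact is due to Kapovich and Kleiner.

\begin{lemma}\label{BS}
Let $G$ be a $\PD_3$-group. If $g\in G$ is conjugate to $g^m$ for some $m$ with $|m|\geq2$, then $g=1$.
\end{lemma}
\begin{proof}
Suppose $g\neq1$. The relation defines a homomorphism from $BS(1,m)=\Z[1/m]\rtimes\Z$ to $G$. It is injective on $\Z[1/m]$, since $g$ has infinite order. It is therefore injective, since $\Z[1/m]$ is its own centraliser. By \cite[Theorem 1.3]{KK05}, a one-ended subgroup of $G$ of type $\mathsf{FP}_2$ and cohomological dimension $2$ contains the fundamental group of a closed aspherical surface. This is impossible for $BS(1,m)$, which is solvable and does not contain $\Z^2$.
\end{proof}

A \emph{$\PD_3$-complex} is a connected finitely dominated complex satisfying Poincar\'e duality in dimension $3$ with all local coefficients. The following structure theorem is needed only for Theorem~\ref{C}. It combines results of Turaev \cite{Tur90}, Crisp \cite{Cri00}, and Hillman \cite{Hil12}; see \cite[\S4]{Hil16}. We write $D_{2p}$ for the dihedral group of order $2p$.

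\begin{thm}[Turaev, Crisp, Hillman]\label{structure}
Let $X$ be an orientable $\PD_3$-complex and let $\nu$ be a freely indecomposable free factor of $\pi_1X$. Then $\nu$ is the fundamental group of an orientable $\PD_3$-complex, and one of the following holds:
\begin{enumerate}[(i)]
\item $\nu$ is an orientable $\PD_3$-group;
\item $\nu$ is finite or infinite cyclic;
\item $\nu$ contains $D_{2p}$ for some odd prime $p$, and is the fundamental group of a finite tree of finite groups in which each edge group is cyclic of order $2$ or $6$ and is proper in both adjacent vertex groups.
\end{enumerate}
\end{thm}

\subsection{The closure of the $3$-manifold groups}
For a symplectic space $V$ over a finite field $\kappa$ of characteristic $2$, Sawin and Wood consider an extension $\mathrm{ASp}_\kappa(V)$ of $\mathrm{Sp}_\kappa(V)$ by $\Hom(V,\FF_2)$, and construct a class $c_V\in H^3(\mathrm{ASp}_\kappa(V);\FF_2)$. We will not need the definitions.

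\begin{defn}
Let $\Gamma$ be finitely generated. A class
\[\tau\in\bH_3(\widehat\Gamma;\widehat\Z)=\Hom\bigl(\bH^3(\widehat\Gamma;\mathbb Q/\Z),\mathbb Q/\Z\bigr)\]
is \emph{admissible} if every irreducible representation $V$ of $\Gamma$ over a finite field $\kappa$ satisfies the following.
\begin{enumerate}[(S1)]
\item $\dim H^1(\Gamma;V)=\dim H^1(\Gamma;V^\vee)$.
\item For each non-zero $u\in\bH^2(\widehat\Gamma;V)$ there is $v\in\bH^1(\widehat\Gamma;V^\vee)$ with $\langle u\cup v,\tau\rangle\neq0$.
\item If $V$ is symplectic and $\kappa$ has odd characteristic, then $\dim H^1(\Gamma;V)$ is even.
\item If $V$ is symplectic, $\kappa$ has characteristic $2$, and $\Gamma\to\mathrm{Sp}_\kappa(V)$ lifts to $\mathrm{ASp}_\kappa(V)$, then $\dim H^1(\Gamma;V)\equiv\langle c_V,\tau\rangle\pmod2$.
\end{enumerate}
\end{defn}

\begin{thm}[Sawin--Wood \cite{SW24}]\label{SW}
Let $\Gamma$ be a finitely generated group.
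\begin{enumerate}
\item If $\Gamma=\pi_1M$ for a closed $3$-manifold $M$, then the image of $[M]$ is admissible.
\item The group $\Gamma$ is approximable if and only if it has an admissible class.
\item If $\tau$ is admissible and $n\geq1$, then there is a closed $3$-manifold $N$ and an isomorphism $(\pi_1N)[n]\cong\Gamma[n]$ under which $[N]$ and $\tau$ have the same image in $H_3(\Gamma[n];\Z)$.
\end{enumerate}
\end{thm}

Parts (1) and (2) are Theorems 1.1 and 1.5 of \cite{SW24}. Part (3) is the form in which the existence half of (2) is proved in \cite[\S\S4 and 8]{SW24}, where surjections are counted with a prescribed image of the fundamental class. We use (3) only to construct the degree one map in Theorem~\ref{A}.

\section{Kernels of degree one maps}\label{s:kernel}

Throughout this section $G$ is an orientable $\PD_3$-group, $\Lambda=\Z G$, and $f\colon M\to BG$ has degree one. A tilde denotes the $G$-cover induced by $f$, and we put $K=H_1(\widetilde M;\Z)$.

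\subsection{A pair of Lagrangians}
Let $H=\Lambda^{2r}$ be the right module of column vectors, with the skew-hermitian form
\[\lambda(x,y)=x^*Jy,\qquad J=\begin{pmatrix}0&1\\-1&0\end{pmatrix},\]
and let $F=\Lambda^r\oplus0$. A \emph{Lagrangian} is a direct summand $L$ of $H$ with $L=L^\perp$. The following is Wall's description of an odd-dimensional surgery kernel \cite[\S6]{Wal70}. We give a proof that does not require $BG$ to be finitely dominated.

\begin{prop}\label{formation}
For some $r$ there is a Lagrangian $L\subseteq H$ with $K\cong H/(F+L)$.
\end{prop}
\begin{proof}
Since $G$ is of type $\mathsf{FP}_2$, the module $K$ is finitely generated. Represent generators by the $r$ components of a link in $M$, each null-homotopic in $BG$. Let $U$ be a tubular neighbourhood of the link and let $E$ be its exterior. Lifts of meridians and longitudes identify $H_1(\partial\widetilde E;\Z)$, with its equivariant intersection form, with $(H,\lambda)$, so that the meridians span $F$.

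Put $P=H_1(\widetilde E;\Z)$. Then $K$ is the quotient of $P$ by the image of $F$, and the longitudes generate $K$. Hence the natural map $\pi\colon H\to P$ is onto. Setting $L=\ker\pi$, we have $K\cong H/(F+L)$. It remains to show that $L$ is a Lagrangian.

Let $V$ be any $G$-module. We first note two consequences of the fact that $f$ is null-homotopic on $U$.
\begin{enumerate}[(a)]
\item \emph{The map $H_2(E;V)\to H_2(G;V)$ is onto.} If $u\in H^1(G;V)$, then $f^*u$ vanishes on $U$, so $f^*u\cap[M]$ comes from $H_2(E;V)$. Its image is $u\cap[G]$, and every class in $H_2(G;V)$ has this form.
\item \emph{The map $H^2(G;V)\to H^2(E;V)$ is injective.} If $f^*u$ vanishes on $E$, then $f^*u\cap[M]$ comes from $H_1(U;V)$. So $u\cap[G]=0$, and $u=0$.
\end{enumerate}
The cover $\widetilde E$ is connected, so we have the five-term exact sequences
\begin{gather*}
H_2(E;V)\to H_2(G;V)\to P\otimes_\Lambda V\to H_1(E;V),\\
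H^1(E;V)\to\Hom_G(P,V)\to H^2(G;V)\to H^2(E;V).
\end{gather*}
By (a), the kernel of $H\otimes_\Lambda V=H_1(\partial E;V)\to H_1(E;V)$ is the image of $L\otimes_\Lambda V$. By (b), the image of $H^1(E;V)\to H^1(\partial E;V)=\Hom_G(H,V)$ consists of the maps vanishing on $L$. Lefschetz duality identifies this kernel with this image. In other words, the isomorphism
\[H\otimes_\Lambda V\to\Hom_G(H,V),\qquad x\otimes v\mapsto\lambda(-,x)v,\]
carries the image of $L\otimes_\Lambda V$ onto the set of maps vanishing on $L$.

Taking $V=\Lambda$ gives $L=L^\perp$. Taking $V=P$ and considering the map $\pi$, we find finitely many $x_i\in L$ and $z_i\in H$ such that $\pi(y)=\sum_i\pi(z_i)\lambda(x_i,y)$ for all $y\in H$. The map $y\mapsto\sum_iz_i\lambda(x_i,y)$ vanishes on $L$, so it induces a section of $\pi$. Thus $L$ is a direct summand.
\end{proof}

\begin{lemma}\label{idempotent}
The Lagrangian $L$ is the image of an idempotent matrix
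\[e=\begin{pmatrix}\alpha&\beta\\\gamma&1-\alpha^*\end{pmatrix}\]
with $r\times r$ blocks, where $\beta^*=\beta$ and $\gamma^*=\gamma$. The kernel of $e$ is isotropic, and
\begin{equation}\label{relations}
\alpha-\alpha^2=\beta\gamma,\qquad\gamma\alpha=\alpha^*\gamma.
\end{equation}
\end{lemma}
\begin{proof}
Write $a^\dagger=J^{-1}a^*J$ for the adjoint of $a$ with respect to $\lambda$, so that
\[\begin{pmatrix}\alpha&\beta\\\gamma&\delta\end{pmatrix}^\dagger=\begin{pmatrix}\delta^*&-\beta^*\\-\gamma^*&\alpha^*\end{pmatrix}.\]
Let $q$ be any projection onto $L$. Then $L^\perp=\ker q^\dagger=\im(1-q^\dagger)$, so the equality $L=L^\perp$ gives $q^\dagger q=0$ and $(1-q)(1-q^\dagger)=0$. Let $e_0=\left(\begin{smallmatrix}1&0\\0&0\end{smallmatrix}\right)$ and put $e=q-qe_0q^\dagger$. Then $eq=q$ and $qe=e$, so $e$ is an idempotent with image $L$. Since $e_0+e_0^\dagger=1$, we have
\[e+e^\dagger=q+q^\dagger-qq^\dagger=1.\]
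This gives the stated shape of $e$ and shows that $\ker e=\im e^\dagger$ is isotropic. The relations \eqref{relations} are the first column of the equation $e^2=e$.
\end{proof}

Let $(V,\omega)$ be a symplectic representation of $G$, and extend $\omega$ to powers of $V$ by orthogonal sum. Then $(a^*)_V$ is the adjoint of $a_V$, and $\omega(x,Jy)$ is a non-degenerate symmetric form on $V^{2r}$. Put $F_V=V^r\oplus0$ and $L_V=\im e_V$.

\begin{lemma}\label{difference}
We have $\dim H^1(M;V)-\dim H^1(G;V)=\dim(F_V\cap L_V)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{degree} the five-term sequence reduces to
\[0\to H^1(G;V)\to H^1(M;V)\to\Hom_G(K,V)\to0.\]
As $V\cong V^\vee$, the last term is dual to $K\otimes_\Lambda V=V^{2r}/(F_V+L_V)$. The idempotents $e_V$ and $1-e_V$ are adjoint, so they have equal rank. Hence $F_V$ and $L_V$ are both half-dimensional, and the codimension of their sum is the dimension of their intersection.
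\end{proof}

\subsection{A trace fixed by Frobenius}
Let $\mathcal R$ be the set of non-trivial elements of $G$ modulo conjugation and inversion. For a square matrix $a$ over $\Lambda$, let $t(a)\in\FF_2[\mathcal R]$ be the image of $\sum_ia_{ii}$ under the additive map which sends $1$ to $0$ and every other $g\in G$ to its class $[g]$. Since $G$ is torsion-free, $[g]\mapsto[g^2]$ defines a linear endomorphism $\Phi$ of $\FF_2[\mathcal R]$. We have
\[t(ab)=t(ba),\qquad t(a^*)=t(a),\qquad t(a^2)=\Phi(t(a)).\]
The first two identities are immediate. The first implies that $a\mapsto t(a^2)$ is additive, so the third need only be checked when $a$ has a single non-zero entry and this entry lies in $G$. In that case it is clear.

Since $G$ has no involutions, the hermitian matrices $\beta$ and $\gamma$ can be written as
\begin{equation}\label{even}
\beta=\beta_0+\beta_1+\beta_1^*,\qquad\gamma=\gamma_0+\gamma_1+\gamma_1^*,
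\end{equation}
where $\beta_0$ and $\gamma_0$ are diagonal matrices with entries in $\Z$.

\begin{prop}\label{trace}
We have $t(\alpha)=0$.
\end{prop}
\begin{proof}
If $h$ is hermitian and $a$ is arbitrary, then $t(a^*h)=t(ha)=t(ah)$, and so $t((a+a^*)h)=0$. Applying this twice to \eqref{even} gives
\[t(\beta\gamma)=t(\beta_0\gamma)=t(\beta_0\gamma_0)=0.\]
By \eqref{relations}, it follows that $\Phi(t(\alpha))=t(\alpha)$.

Let $S\subseteq\mathcal R$ be the support of $t(\alpha)$. Then $S\subseteq\Phi(S)$. As $S$ is finite, $\Phi$ permutes $S$. So if $[g]\in S$, then $g$ is conjugate to $g^{\pm2^j}$ for some $j\geq1$. This contradicts Lemma~\ref{BS}, and therefore $S$ is empty.
\end{proof}

\subsection{Characteristic two}

\begin{prop}\label{two}
If $V$ is a symplectic representation of $G$ over a field $\kappa$ of characteristic $2$, then $\dim(F_V\cap L_V)$ is even.
\end{prop}
\begin{proof}
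We may assume $\kappa$ is algebraically closed. Put $W=V^r$. Since $L_V$ is the fixed space of $e_V$, we can identify
\[F_V\cap L_V=\{w\in W:\alpha_Vw=w,\ \gamma_Vw=0\}.\]
Consider the form $B(x,y)=\omega(\gamma_Vx,y)$ on $W$. It is alternating by \eqref{even}, and its radical is $\ker\gamma_V$. By \eqref{relations} the operator $\alpha_V$ is self-adjoint for $B$, so its generalised eigenspaces $W_c$, for $c\in\kappa$, are mutually orthogonal. The radical of $B|_{W_c}$ is thus $W_c\cap\ker\gamma_V$. An alternating form has even rank, and hence
\[\dim W_c\equiv\dim(W_c\cap\ker\gamma_V)\pmod2.\]
By \eqref{relations} again, $\alpha_V(1-\alpha_V)$ vanishes on $\ker\gamma_V$. So $W_c\cap\ker\gamma_V$ is zero for $c\neq0,1$, and equals $F_V\cap L_V$ for $c=1$. Therefore, in $\kappa$,
\[\tr\alpha_V=\sum_cc\dim W_c=\dim(F_V\cap L_V).\]
The character $G\to\kappa$ of $V$ is invariant under conjugation and inversion, and it vanishes at $1$ because $\dim V$ is even. So it induces an additive map $\FF_2[\mathcal R]\to\kappa$, which sends $t(\alpha)$ to $\tr\alpha_V$. Proposition~\ref{trace} now gives $\tr\alpha_V=0$.
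\end{proof}

\subsection{Odd characteristic}
Here we lift to characteristic zero and use quaternionic structures, as was done for manifolds in \cite{DM89} and \cite[\S2]{SW24}.

\begin{prop}\label{odd}
If $V$ is a symplectic representation of $G$ over a finite field $\kappa$ of odd characteristic $p$, then $\dim(F_V\cap L_V)$ is even.
\end{prop}
\begin{proof}
Let $Q$ be the image of $G$ in $\mathrm{GL}(V)$ and put $R=\Z_{(p)}Q$. By Swan's theorem $L\otimes_\Lambda R$ is free. The form $\lambda$ identifies its isotropic complement $(\ker e)\otimes_\Lambda R$ with its dual, so both have rank $r$. A basis and the dual basis form the columns of a matrix $A\in\mathrm{GL}_{2r}(R)$ with $A^*JA=J$ and $A_VF_V=L_V$. For a representation $W$ of $Q$ in characteristic $0$ or $p$, put $d(W)=\det A_W$. This is multiplicative in short exact sequences, so it extends to virtual representations.

We claim that $d(\chi)=1$ for every real-valued virtual complex character $\chi$. Let $W$ be an irreducible complex representation. The matrix $A$ preserves the perfect pairing $\langle x,Jy\rangle$ between $W^{2r}$ and $(W^\vee)^{2r}$, so $d(W)d(W^\vee)=1$. If $W$ is orthogonal, then $A_W$ preserves a symplectic form, so $d(W)=1$. If $W$ is symplectic, then it has an invariant quaternionic structure. This commutes with $A_W$, because $A$ has rational coefficients. Hence $d(W)$ is a positive real number, and $d(W)^2=1$ gives $d(W)=1$. A real-valued virtual character is an integral combination of self-dual irreducible characters and characters of sums $W\oplus W^\vee$, so the claim follows.

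Fix a prime over $p$ in a sufficiently large cyclotomic field, with residue field containing $\kappa$. Let $\varphi$ be the Brauer character of $V$, and put $\chi(g)=\varphi(g_{p'})$, where $g_{p'}$ is the $p$-regular part of $g\in Q$. Then $\chi$ is a virtual character whose reduction is the class of $V$ \cite[\S18.4]{Ser77}. It is real-valued because $V$ is self-dual. The entries of $A$ are $p$-integral, so $d$ commutes with reduction. Thus $\det A_V=1$.

Finally, $A_V$ is an isometry of the symmetric form on $V^{2r}$, and $F_V$ is a half-dimensional isotropic subspace. An isometry of determinant $1$ preserves each of the two families of such subspaces, which means that $F_V\cap A_VF_V$ has even codimension in $F_V$. Since $\dim F_V=r\dim V$ is even, we are done.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
Combine Lemma~\ref{difference} with Propositions~\ref{two} and~\ref{odd}.
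\end{proof}

\section{Approximation by $3$-manifolds}\label{s:approx}

\subsection{Poincar\'e duality groups}\label{ss:groups}

\begin{thm}\label{admissible}
Let $G$ be an orientable $\PD_3$-group. Then the image of $[G]$ in $\bH_3(\widehat G;\widehat\Z)$ is admissible. In particular, $G$ is approximable.
\end{thm}
\begin{proof}
Let $V$ be an irreducible representation of $G$ over a finite field $\kappa$, and let $Q$ be the image of $G$ in $\mathrm{GL}(V)$. By Swan's theorem, the terms of a finite projective resolution of $\Z$ over $\Z G$ become free over $\kappa Q$. Hence
\[\sum_i(-1)^i\dim H^i(G;V)=\dim V\cdot\sum_i(-1)^i\dim H^i(G;\kappa)=0.\]
Now $H^{3-i}(G;V)$ is dual to $H^i(G;V^\vee)$, and irreducibility gives $\dim H^0(G;V)=\dim H^0(G;V^\vee)$. This proves (S1). Condition (S2) follows from the same duality, because $\bH^2(\widehat G;V)$ injects into $H^2(G;V)$ and $\bH^1(\widehat G;V^\vee)=H^1(G;V^\vee)$.

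Suppose that $V$ is symplectic, and choose a degree one map $f\colon M\to BG$. By Lemma~\ref{degree}, $V$ is irreducible as a representation of $\pi_1M$. So (S3) and (S4) hold for $M$, by Theorem~\ref{SW}(1). A lift of $G$ to $\mathrm{ASp}_\kappa(V)$ gives one of $\pi_1M$, and then $\langle c_V,[M]\rangle=\langle c_V,[G]\rangle$. Theorem~\ref{D} now transfers (S3) and (S4) from $M$ to $G$. The last assertion follows from Theorem~\ref{SW}(2).
\end{proof}

\subsection{Milnor's condition}\label{ss:milnor}
Corollary~\ref{B} follows from Theorem~\ref{admissible} and the next lemma.

\begin{lemma}\label{milnor}
Let $\Gamma$ be approximable and let $N$ be a normal subgroup of finite index with $H^1(N;\FF_2)=0$. Then $Q=\Gamma/N$ acts freely on a closed $3$-manifold with the mod $2$ homology of $S^3$, and every involution in $Q$ is central.
\end{lemma}
\begin{proof}
Let $n$ be the order of $\FF_2Q\rtimes Q$ and choose $M$ with $(\pi_1M)[n]\cong\Gamma[n]$. This gives a surjection $\pi_1M\to Q$; let $M'$ be the corresponding cover. For a group mapping to $Q$, the $1$-cocycles with values in $\FF_2Q$ are the lifts to $\FF_2Q\rtimes Q$. Such lifts of $\pi_1M$ and of $\Gamma$ factor through $\Gamma[n]$, so by Shapiro's lemma
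\[H^1(M';\FF_2)\cong H^1(\Gamma[n];\FF_2Q)\cong H^1(N;\FF_2)=0.\]
Thus $M'$ is a mod $2$ homology sphere on which $Q$ acts freely. The last assertion is Milnor's theorem \cite{Mil57}.
\end{proof}

\subsection{Poincar\'e complexes}\label{ss:complexes}

\begin{lemma}\label{permanence}
Finite index subgroups, finite free products, and free factors of approximable groups are approximable.
\end{lemma}
\begin{proof}
Let $\Delta$ have index $d$ in an approximable group $\Gamma$. Given $n$, put $m=(nd)!$ and choose $M$ with $(\pi_1M)[m]\cong\Gamma[m]$. Every subgroup of index at most $nd$ in $\Gamma$ or in $\pi_1M$ contains the kernel of the map to $\Gamma[m]$. So $\Delta$ corresponds to a $d$-fold cover $M'$ of $M$ with $(\pi_1M')[n]\cong\Delta[n]$.

For free products, take connected sums and use $(A*B)[n]\cong(A[n]*B[n])[n]$.

Now let $\Gamma=A*B$ have an admissible class $\tau$, and let $\rho\colon\Gamma\to A$ be the retraction killing $B$. By Theorem~\ref{SW}(2), it suffices to show that $\rho_*\tau$ is admissible. If $V$ is an irreducible representation of $A$ over $\kappa$, then
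\[\dim H^1(\Gamma;V)=\dim H^1(A;V)+\dim V\cdot\dim\Hom(B,\kappa).\]
So (S1), (S3), and (S4) pass from $\Gamma$ to $A$. For (S2), let $u\in\bH^2(\widehat A;V)$ be non-zero. Then $\rho^*u\neq0$, so there is $v\in\bH^1(\widehat\Gamma;V^\vee)$ with $\langle\rho^*u\cup v,\tau\rangle\neq0$. The classes $\rho^*u\cup v$ and $\rho^*(u\cup v|_A)$ agree on $\widehat A$ and both vanish on $\widehat B$. They are therefore equal, because $\bH^3(\widehat\Gamma;\kappa)\cong\bH^3(\widehat A;\kappa)\oplus\bH^3(\widehat B;\kappa)$ by restriction \cite[\S IV.1]{NSW08}. Hence $\langle u\cup v|_A,\rho_*\tau\rangle\neq0$.
\end{proof}

\begin{lemma}\label{dihedral}
Let $\nu$ be the fundamental group of an orientable $\PD_3$-complex. If $\nu$ is virtually free and contains $D_{2p}$ for an odd prime $p$, then $\nu$ is not approximable.
\end{lemma}
\begin{proof}
Let $\nu_0$ be a free normal subgroup of finite index. The subgroup $\nu_0\rtimes D_{2p}$ is the fundamental group of a finite cover, which is again an orientable $\PD_3$-complex. Let $\nu_1$ be a freely indecomposable free factor of this subgroup containing a conjugate of $D_{2p}$. Every finite subgroup of $\nu_1$ embeds in $D_{2p}$. So by Theorem~\ref{structure}, $\nu_1$ is a tree product of $m\geq1$ copies of $D_{2p}$ over subgroups of order $2$. As all involutions in $D_{2p}$ are conjugate,
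\[\nu_1\cong\langle a,b_1,\dots,b_m\mid a^2,\ b_i^p,\ (ab_i)^2\quad(1\leq i\leq m)\rangle.\]
Killing $b_2,\dots,b_m$ maps $\nu_1$ onto $D_{2p}$. The kernel $N$ is generated by elements of odd order, so $H^1(N;\FF_2)=0$. By Lemma~\ref{milnor} the group $\nu_1$ is not approximable, and by Lemma~\ref{permanence} neither is $\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Write $\pi_1X$ as a free product of finitely many groups as in Theorem~\ref{structure}. Suppose that all its finite subgroups are approximable. By Lemma~\ref{milnor} none of them is $D_{2p}$, so no factor has type (iii). Factors of type (i) are approximable by Theorem~\ref{admissible}, finite factors are so by hypothesis, and $\Z=\pi_1(S^1\times S^2)$. Lemma~\ref{permanence} shows that $\pi_1X$ is approximable.

Conversely, suppose that $\pi_1X$ is approximable. Then so is each factor, and by Lemma~\ref{dihedral} no factor has type (iii). Hence every non-trivial finite subgroup is conjugate into a finite factor, and is approximable by Lemma~\ref{permanence}.
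\end{proof}

\subsection{Invisible surgeries}\label{ss:surgery}
Theorem~\ref{SW} produces manifolds that map only to classifying spaces of finite quotients of $G$. In this section we alter them so that they map to $BG$.

Fix $n$ and put $k=n!$. For closed $3$-manifolds, write $M\sim N$ if
\[|\Hom(\pi_1M,Q)|=|\Hom(\pi_1N,Q)|\quad\text{whenever }|Q|\leq n.\]
By the solution of the restricted Burnside problem \cite{HH56,Zel90,Zel91}, a finitely generated group $G$ has a largest finite quotient of exponent dividing $k$. We denote it by $\overline G$.

\begin{prop}\label{transfer}
Let $G$ be a finitely generated group. Let $f_0\colon M_0\to BG$ and $N\to B\overline G$ be $\pi_1$-surjective maps from closed $3$-manifolds, such that $[M_0]$ and $[N]$ have the same image in $H_3(\overline G;\Z)$. Then there is a framed link in $M_0$, with all components null-homotopic in $BG$, on which surgery gives a manifold $M\sim N$.
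\end{prop}

The first step below is the usual passage from bordism to surgery, as in \cite{CGO01}. The $k$-fold twists used in the third step are familiar from Fox's congruence of knots; see \cite{Lac96}.

\begin{proof}
Write $M_0(\mathcal L)$ for the result of surgery on a framed link $\mathcal L\subset M_0$.

\emph{Step 1: a link that is trivial in $\overline G$.}
There is a connected oriented bordism over $B\overline G$ from $M_0$ to $N$. Give it a handle decomposition without $0$- or $4$-handles. Since $\pi_1M_0\to\overline G$ is onto, the core of each $1$-handle can be closed up through $M_0$ to a circle that is trivial in $\overline G$. Surgery on these circles, in the interior of the bordism, trades the $1$-handles for $2$-handles, and the map to $B\overline G$ extends. Working from $N$, we trade the $3$-handles in the same way. Only $2$-handles remain. So $N=M_0(\mathcal L)$ for a framed link $\mathcal L$ whose components are trivial in $\overline G$.

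\emph{Step 2: pushing one component.}
Let $C$ be a component of $\mathcal L$ and let $x\in C$. Let $\Sigma\subset M_0$ be a compact connected oriented surface with boundary which meets $\mathcal L$ only in the interior point $x$, transversely. Choose a collar $\Sigma\times[0,1]$, with $\Sigma=\Sigma\times\{0\}$, which meets a tubular neighbourhood of $\mathcal L$ in $D\times[0,1]$ for a disc $D$ about $x$. We take the collar direction to agree with an orientation of $C$.

Let $\mathcal B$ be the group of isotopies $\phi=(\phi_s)_{s\in[0,1]}$ of $\Sigma$ which fix a neighbourhood of $\partial\Sigma$ and satisfy $\phi_0=\mathrm{id}$ and $\phi_1|_D=\mathrm{id}$. Sending $\phi$ to its \emph{track} $s\mapsto\phi_s(x)$ defines a surjective homomorphism $\mathcal B\to\pi_1(\Sigma,x)$. Applying $(y,s)\mapsto(\phi_s(y),s)$ inside the collar turns $\mathcal L$ into a new framed link $\mathcal L_\phi$. This multiplies the class of $C$ in $\pi_1(M_0,x)$ by the track of $\phi$, say on the left, and leaves the other components unchanged.

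Let $S=\Sigma\smallsetminus\operatorname{int}D$ and $Y=S\times[0,1]$. The manifold $M_0(\mathcal L_\phi)$ is obtained from $M_0(\mathcal L)$ by removing the handlebody $Y$ and gluing it back by the homeomorphism of $\partial Y$ which is $\phi_1$ on $S\times\{1\}$ and the identity elsewhere. Call $\phi$ \emph{invisible} if this homeomorphism acts trivially on $\Hom(\pi_1\partial Y,Q)$ whenever $|Q|\leq n$, where the basepoint lies in $S\times\{0\}$. The invisible isotopies form a normal subgroup of finite index in $\mathcal B$. If $\phi$ is invisible, then van Kampen's theorem gives $M_0(\mathcal L_\phi)\sim M_0(\mathcal L)$.

\emph{Step 3: two supplies of invisible isotopies.}
First, build $\Sigma$ from a disc by attaching bands along generators of $\pi_1M_0$. Then $\mathcal B$ surjects onto $G$, and the tracks of the invisible isotopies form a normal subgroup $G_0$ of finite index in $G$.

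Second, given $g\in G$, take $\Sigma$ to be an annulus whose core passes through $x$ and maps to $g$. Let $\phi$ rotate a neighbourhood of the core $k$ times. Its track maps to $g^k$, and $\phi_1|_S$ is a product of $k$th powers of two Dehn twists. Such a power changes a loop by inserting conjugates of $k$th powers. Since every group of order at most $n$ has exponent dividing $k$, the isotopy $\phi$ is invisible. This second move is available for every link and every $g$.

\emph{Step 4: making the link trivial in $G$.}
Let $c\in G$ be the class of $C$, and let $G^k$ be the subgroup generated by all $k$th powers. The group $G/G^kG_0$ is finite of exponent dividing $k$, so it is a quotient of $\overline G$. By Step 1 we can therefore write
\[c^{-1}=g_m^k\cdots g_1^k\,h\qquad\text{with }h\in G_0.\]
Apply an invisible isotopy of the first kind with track $h$, and then isotopies of the second kind with tracks $g_1^k,\dots,g_m^k$. The component $C$ becomes trivial in $G$, the other components do not move, and the surgered manifold is unchanged up to $\sim$. Repeating Steps 2--4 for each component completes the proof.
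\end{proof}

\subsection{Proof of the main theorem}\label{ss:A}

\begin{proof}[Proof of Theorem~\ref{A}]
Let $k$ and $\overline G$ be as in Section~\ref{ss:surgery}, and let $f_0\colon M_0\to BG$ be any degree one map. By Theorem~\ref{admissible}, we may apply Theorem~\ref{SW}(3) to $[G]$ with $n$ replaced by $\max\{n,|\overline G|\}$. We obtain a closed $3$-manifold $N$ with $(\pi_1N)[n]\cong G[n]$, and a surjection $\pi_1N\to\overline G$ under which $[N]$ and $[G]$ have the same image. Proposition~\ref{transfer} gives a manifold $M_1\sim N$. The map $f_0$ extends over the trace of the surgery, so there is a degree one map $f_1\colon M_1\to BG$.

By Myers \cite{Mye93} and Thurston's hyperbolisation theorem \cite{Thu82}, there is a null-homotopic knot in $M_1$ with hyperbolic complement. Let $\mu$ and $\ell$ be a meridian and a longitude, and let $M$ be the Dehn filling of the exterior along $\mu\ell^{jk}$. For large $j$ the manifold $M$ is hyperbolic, by Thurston's Dehn surgery theorem. A homomorphism to a group of order at most $n$ kills $\mu\ell^{jk}$ if and only if it kills $\mu$, so $M\sim M_1$. Homotope $f_1$ to be constant on a neighbourhood of the knot. Extending by a constant over the new solid torus gives a degree one map $f\colon M\to BG$.

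Let $|Q|\leq n$. By Lemma~\ref{degree}, the map $f^*\colon\Hom(G,Q)\to\Hom(\pi_1M,Q)$ is injective. Both sets are finite of cardinality $|\Hom(\pi_1N,Q)|$, so it is a bijection.
\end{proof}

\section{A non-aspherical example}\label{s:example}
The following calculation shows that the parity theorem is not a formal consequence of Poincar\'e duality.

\begin{example}
Let $X$ be Swan's $\PD_3$-complex with fundamental group $S_3$. Its fundamental class generates $H_3(S_3;\Z)\cong\Z/6$. Let $M=\mathbb{RP}^3\,\#\,L(3,1)$. For one of the two orientations of $M$, the surjection $\pi_1M=\Z/2*\Z/3\to S_3$ sends $[M]$ to the same generator.

Let $V=\FF_2^2$ be the standard representation of $S_3=\mathrm{Sp}_2(\FF_2)$. It is a projective module, so $H^1(X;V)=0$. On the other hand, the spaces of $V$-valued $1$-cocycles on $\Z/2$ and $\Z/3$ have dimensions $1$ and $2$, and $V$ has no invariant vectors. Hence
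\[\dim H^1(M;V)=1+2-2=1.\]
The two parities differ. In terms of our argument, an element of order $3$ in $S_3$ is conjugate to its square and has non-zero trace on $V$. It is exactly such elements that Lemma~\ref{BS} excludes from a $\PD_3$-group.
\end{example}

\end{document}
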